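\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}{Assumption}

\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\on}{\operatorname}
\newcommand{\NE}{\overline{\on{NE}}}
\newcommand{\eps}{\epsilon}

\title{Fano manifolds covered by non-extremal lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $r\geq 2$, we construct a Fano manifold $X\subset\PP^N$ with $-K_X=\sO_X(r)$ which has a unique covering family of lines, such that the class of these lines does not span an extremal ray of the cone of curves. The manifold $X$ is a complete intersection in a projective bundle over a smooth complete variety which is not projective. The same construction gives projective manifolds of every dimension $n\geq 6r-1$ covered by non-extremal lines of anticanonical degree $r$. Hence the extremality theorems of Beltrametti--Sommese--Wi\'sniewski and Novelli--Occhetta are optimal up to a constant factor.
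\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An extremality theorem says that the class of a given family of rational curves spans an extremal ray of the cone of curves. For a covering family, this turns the rational quotient, which is only a rational map, into an elementary Mori contraction. For covering families of lines of large anticanonical degree, such a theorem was proved by Beltrametti--Sommese--Wi\'sniewski \cite{BSW}. Bonavero--Casagrande--Druel \cite{BCD} asked whether extremality holds for every covering and quasi-unsplit family. They proved it for toric varieties, and when the rational quotient has dimension at most three. In this paper, we study the original case of lines, and in particular lines on Fano manifolds.

Let $X\subset \PP^N$ be a smooth complex projective variety of dimension $n$. A \emph{family of lines} is an irreducible component $V$ of the Hilbert scheme of lines on $X$. It is \emph{covering} if its lines pass through every point of $X$. We write $[V]$ for the numerical class of these lines.

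\begin{ques}\label{ques}
Let $V$ be a covering family of lines on $X$. Does $[V]$ span an extremal ray of $\NE(X)$? Is this true at least when $X$ is a Fano manifold?
\end{ques}

We obtain the following results.
\begin{itemize}
\item The answer to both parts of Question \ref{ques} is negative, even when $-K_X$ is a multiple of the hyperplane class.
\item A lower bound on $-K_X\cdot V$ which forces extremality has to grow linearly with $n$.
\item The lines in our examples are contracted by a morphism onto a smooth complete variety which is not projective.
\end{itemize}

\subsection{Fano manifolds}

\begin{thm}\label{thm-fano}
For every $r\geq 2$ there is a smooth projective variety $X\subset\PP^N$ with the following properties.
\begin{enumerate}
\item $-K_X=\sO_X(r)$. In particular, $X$ is a Fano manifold.
\item $X$ has exactly one covering family of lines $V$.
\item There are lines $\ell_1,\ldots,\ell_4$ on $X$, none of them numerically proportional to $[V]$, such that
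\[
4[V]=[\ell_1]+[\ell_2]+[\ell_3]+[\ell_4].
\]
\end{enumerate}
Therefore $[V]$ does not span an extremal ray of $\NE(X)$.
\end{thm}

A family of lines is unsplit. So the question of \cite{BCD} has a negative answer even if one assumes at the same time that the variety is a Fano manifold and that the curves are lines.

\subsection{The bound on the anticanonical degree}

The class $[V]$ of a covering family of lines is extremal when $-K_X\cdot V\geq (n+2)/2$ by \cite{BSW}. Novelli--Occhetta lowered the bound to $(n+1)/2$ in \cite{NO11} and to $(n-1)/2$ in \cite{NO12}. We show that it cannot be lowered to $(n+1)/6$.

\begin{thm}\label{thm-linear}
For all $r\geq 2$ and $n\geq 6r-1$, there is a smooth projective variety $X\subset\PP^N$ of dimension $n$ which satisfies (2) and (3) of Theorem \ref{thm-fano}, with $-K_X\cdot V=r$.
\end{thm}

\begin{rmk}
Let $n(r)$ be the smallest dimension in which there is a non-extremal covering family of lines of anticanonical degree $r$. By \cite{NO12} and Theorem \ref{thm-linear},
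\[
2r+2\leq n(r)\leq 6r-1.
\]
We do not determine $n(r)$. The Fano manifolds of Theorem \ref{thm-fano} have much larger dimension, which we have not tried to minimize.
\end{rmk}

\subsection{Non-projective quotients}

Both theorems come from one construction. We first build a smooth complete variety $Y$ containing four rational curves whose sum is numerically trivial. We then build a coherent sheaf $\sE$ of rank $r$ on $Y$ whose restriction to each of these curves is a direct sum of copies of $\sO(1)$. Taking determinants shows that no vector bundle has this property. It is possible for $\sE$ because its fibre dimension jumps along two of the curves. The main point is that $X=\PP(\sE)$ is smooth and its tautological line bundle is very ample.

\begin{thm}\label{thm-quotient}
The varieties in Theorems \ref{thm-fano} and \ref{thm-linear} can be chosen to admit a morphism $\pi:X\to Y$ onto a smooth complete non-projective variety, such that $\pi$ contracts the lines of $V$, every fibre of $\pi$ is a linear subspace of $\PP^N$, and the general fibre has dimension $r-1$.
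\end{thm}

\begin{rmk}
The variety $Y$ is a complete quotient by $\CC^*$ of the kind studied by Bia\l ynicki-Birula--\'Swi\k ecicka \cite{BSw} and Bia\l ynicki-Birula--Sommese \cite{BSo}. The idea of destroying projectivity by making opposite choices over disjoint loci goes back to Hironaka, see \cite[Appendix B, Example 3.4.1]{Ha}. Sheaves with smooth projectivization were studied by Ballico--Wi\'sniewski \cite{BW}. It was shown in \cite{BCD} that extremality can fail only if some equivalence classes of the family have larger dimension than the general one, so the jumping fibres are unavoidable.
\end{rmk}

\section{Preliminary on projectivized sheaves}

We work over $\CC$ and write line bundles additively. For a coherent sheaf $\sE$, we set $\PP(\sE):=\on{Proj}\on{Sym}\sE$.

We use two standard forms of Bertini's theorem (see \cite{Kl}). Let $\Phi$ be a finite dimensional space of sections which generates a vector bundle $G$ on a smooth variety, and let $\varphi\in\Phi$ be general.
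\begin{itemize}
\item The zero scheme of $\varphi$ is empty or smooth of codimension $\on{rk}G$.
\item If $G=\mathcal{H}om(F_1,F_0)$ with $a=\on{rk}F_1\leq b=\on{rk}F_0$, then the locus where $\varphi$ has rank $a-\kappa$ is empty or has codimension $\kappa(b-a+\kappa)$.
\end{itemize}

We also need a criterion for very ampleness which does not assume that the base is projective.

\begin{lemma}\label{lem-very-ample}
Let $\sE$ be a coherent sheaf on a complete variety $Y$ of positive dimension. Suppose that $H^0(Y,\sE)\to H^0(Z,\sE|_Z)$ is surjective for every subscheme $Z\subset Y$ of length two. Then $\sO_{\PP(\sE)}(1)$ is very ample.
\end{lemma}

\begin{proof}
The sheaf $\sE$ is globally generated, so there is a proper morphism $g:\PP(\sE)\to\PP(H^0(Y,\sE))$. It is a closed embedding if it embeds every subscheme of length two. Such a subscheme lies in $\PP(\sE|_Z)$ for some $Z=\on{Spec}B$ of length two. The map
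\[
\on{Sym}_{\CC}H^0(Y,\sE)\to \on{Sym}_B H^0(Z,\sE|_Z)
\]
is surjective in positive degrees. Hence $g$ embeds $\PP(\sE|_Z)$.
\end{proof}

\section{A complete non-projective quotient}\label{sec:Y}

\subsection{A geometric construction}

Fix integers $m\geq 2$, $p\geq 1$, $e\geq 1$ and $f\geq 0$. Let
\[
Q:=\{x_+x_-=x_1^2+\cdots+x_m^2\}\subset\PP^{m+1},\qquad
W:=Q\times Q\times(\PP^e)^p\times\PP^f .
\]
The coordinates on the second quadric carry a prime. The torus $T=\CC^*$ acts on $W$ by scaling the coordinates with the following weights.
\begin{itemize}
\item On each $Q$, the coordinate $x_\pm$ has weight $\pm1$ and $x_1,\ldots,x_m$ have weight $0$.
\item On each $\PP^e$, the coordinate $u_0$ has weight $0$ and $u_1,\ldots,u_e$ have weight $1$.
\item On $\PP^f$, the coordinate $v_0$ has weight $0$ and $v_1,\ldots,v_f$ have weight $-1$.
\end{itemize}
If $x_+x_-\neq0$, then some $x_j\neq 0$. Hence a point which is not fixed has, in some factor, two nonzero coordinates whose weights differ by one. So its stabilizer is trivial.

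Consider the set of \emph{types}
\[
\Lambda:=\{c=(\eps_1,\eps_2,i,\eta)\ |\ \eps_1,\eps_2\in\{-1,0,1\},\ 0\leq i\leq p,\ \eta\in\{-1,0\}\}\subset\mathbb Z^4,
\]
ordered componentwise. Given $w\in W$, record the smallest weight of a nonzero coordinate in each factor, and add up the $p$ numbers coming from $(\PP^e)^p$. This gives a type $\lambda_-(w)$. The largest weights give a type $\lambda_+(w)$. These are the types of the fixed points $\lim_{t\to0}tw$ and $\lim_{t\to\infty}tw$.

For integers $a_1,\ldots,a_4,q$, we write
\[
L=(a_1,a_2,a_3,a_4;q)
\]
for the line bundle $\sO(a_1,a_2,a_3,\ldots,a_3,a_4)$ on $W$, linearized so that a monomial of weight $\omega$ is a section of weight $\omega+q$. We set
\[
\mu_L(c):=a_1\eps_1+a_2\eps_2+a_3i+a_4\eta+q .
\]
We call $L$ \emph{positive} if all $a_j\geq1$. A positive $L$ is ample. By the Hilbert--Mumford criterion \cite{MFK}, the point $w$ is semistable for a positive $L$ if and only if
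\begin{equation}\label{eq-HM}
\mu_L(\lambda_-(w))\leq 0\leq\mu_L(\lambda_+(w)),
\end{equation}
and it is stable if and only if both inequalities are strict.

Let $A:=(1,1,6,6p-3;0)$. Then
\begin{equation}\label{eq-sh}
\mu_A=s+3h,\qquad\text{where } s:=\eps_1+\eps_2,\quad h:=2i+(2p-1)\eta .
\end{equation}
We have $|s|\leq2$, and $h=0$ only if $i=\eta=0$. Hence $\mu_A$ vanishes exactly at the three \emph{special} types
\[
c_\eps:=(\eps,-\eps,0,0),\qquad \eps\in\{-1,0,1\}.
\]
Define $\sigma:\Lambda\to\{\pm1\}$ to be the sign of $\mu_A$ at the non-special types, and set
\[
\sigma(c_0)=1,\qquad \sigma(c_1)=\sigma(c_{-1})=-1 .
\]
Since $A$ is positive, we have
\begin{equation}\label{eq-monotone}
\sigma(c)=1 \text{ if } c>c_\eps,\qquad \sigma(c)=-1\text{ if } c<c_\eps .
\end{equation}
Let
\[
U:=\{w\in W\ |\ \sigma(\lambda_-(w))=-1,\ \sigma(\lambda_+(w))=1\}.
\]

\begin{prop}\label{prop-Y}
The set $U$ is open and dense. It is a principal $T$-bundle over a smooth complete variety $Y$ of dimension $2m+pe+f-1$.
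\end{prop}

\begin{proof}
The set $U$ contains the points with all coordinates nonzero, and it lies in $W^{ss}(A)$. Let $\psi:W^{ss}(A)\to\overline Y$ be the GIT quotient, which is projective. Let $W_\eps$ be the set of fixed points of type $c_\eps$. These three sets are disjoint, closed and invariant in $W^{ss}(A)$, so their images are disjoint and closed. Hence the open sets
\[
\overline Y_+:=\overline Y\setminus\psi(W_1\cup W_{-1}),\qquad \overline Y_-:=\overline Y\setminus\psi(W_0)
\]
cover $\overline Y$. If $w\in W^{ss}(A)$ and one of $\lambda_\pm(w)$ is $c_\eps$, then the orbit closure of $w$ meets $W_\eps$, so $\psi(w)\in\psi(W_\eps)$.

Let $A^\pm:=2A+(0,0,0,0;\pm1)$. The function $\mu_{A^\pm}$ has sign $\sigma$ at the non-special types and sign $\pm$ at the special ones. So the semistable locus $W^\pm$ of $A^\pm$ consists of stable points and lies in $W^{ss}(A)$. The stabilizers on $W^\pm$ are trivial. By Luna's slice theorem, $W^\pm$ is a principal $T$-bundle over a smooth projective variety $Y^\pm$, which maps to $\overline Y$.

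The set $U$ coincides with $W^+$ over $\overline Y_+$ and with $W^-$ over $\overline Y_-$. Therefore $U$ is open, and the restrictions $Y^\pm|_{\overline Y_\pm}$ glue to a quotient $Y=U/T$. Properness is local on the target, so $Y\to\overline Y$ is proper.
\end{proof}

A linearized line bundle $L$ on $W$ descends to a line bundle on $Y$, which we also denote by $L$. Invariant sections descend to sections.

Let $S_0\subset Y$ be the locus where $\lambda_+=c_0$. For $\eps=\pm1$, let $S_\eps\subset Y$ be the locus where $\lambda_-=c_\eps$. The three loci are disjoint, since they lie over disjoint subsets of $\overline Y$. Outside
\[
S:=S_{-1}\cup S_0\cup S_1,
\]
both $\lambda_-$ and $\lambda_+$ are non-special.

\begin{lemma}\label{lem-S}
\begin{enumerate}
\item The locus $S_0$ is the common zero set of the $pe+2$ coordinates of weight $1$. At a point of $S_0$, every factor has a nonzero coordinate of weight $0$, and the coordinates of weight $1$ have independent differentials on the product of the affine cones over the factors of $W$. In particular, $S_0$ has codimension $pe+2$.
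\item For $\eps=\pm1$, we have $S_\eps\simeq\PP^{m+pe-1}$ and $L|_{S_\eps}\simeq\sO(-\mu_L(c_\eps))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coordinates of weight $1$ vanish at $w$ if and only if $\lambda_+(w)\leq c_0$. On $U$, this means $\lambda_+(w)=c_0$ by (\ref{eq-monotone}). Then every factor has a nonzero coordinate of weight $0$. Where $x_j\neq0$, the equation of the cone over $Q$ can be solved locally for $x_j$. This gives the independence.

(2) The set $\{w\in W\ |\ \lambda_-(w)=c_1\}$ is an affine space with coordinates $x'_j/x'_-$ and $u_j/u_0$, all of weight $1$. By (\ref{eq-monotone}), its intersection with $U$ is the complement of the origin. On this affine space, $L$ is trivialized by a Laurent monomial $g$ in $x_+,x'_-,u_0,v_0$, which is a section of weight $\mu_L(c_1)$. The invariant rational sections are the products of $g$ with homogeneous functions of degree $-\mu_L(c_1)$. The case $\eps=-1$ is symmetric.
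\end{proof}

\begin{lemma}\label{lem-KY}
We have $-K_Y=(m,m,e+1,f+1;f-pe)$.
\end{lemma}

\begin{proof}
Since $U\to Y$ is a principal $T$-bundle, $K_Y$ is the descent of $K_W$ with its natural linearization. Take the wedge product of the logarithmic differentials of the functions $x_j/x_+$, $x'_j/x'_-$, $u_j/u_0$ and $v_j/v_0$, for $j\geq1$. This form is invariant. Its divisor is minus the divisor of the product of all coordinates other than $x_\pm$ and $x'_\pm$. This monomial has the stated multidegree and has weight $pe-f$.
\end{proof}

\subsection{Invariant sections}

For a positive $L$, let $Y_L\subset Y$ be the open set where both inequalities in (\ref{eq-HM}) are strict.

\begin{lemma}\label{lem-sections}
Let $L$ be positive. Then $H^0(W,L)^T$ generates $L$ at every point of $Y$ satisfying (\ref{eq-HM}). It defines a locally closed embedding of $Y_L$ in a projective space.
\end{lemma}

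\begin{proof}
The variety $Y_L$ is an open subset of the GIT quotient $W/\!/_LT$. So it suffices to show that the ring $\bigoplus_k H^0(W,kL)^T$ is generated in degree one.

By the equations of the quadrics, $H^0(W,kL)^T$ is spanned by monomials $g$ of weight $-kq$ which are divisible neither by $x_+x_-$ nor by $x'_+x'_-$. The variables of $g$ from any one factor of $W$ then have weights in a set of two consecutive integers. Write $g=g_1\cdots g_k$, where each $g_j$ is a monomial with the multidegree of $L$.

Suppose that the weights of the $g_j$ are not all $-q$. After renumbering, $\on{wt}(g_1)>-q>\on{wt}(g_2)$. In some factor of $W$, the variables of $g_1$ have larger total weight than those of $g_2$. In that factor, $g_1$ contains a variable of the higher weight and $g_2$ contains a variable of the lower weight. Exchanging them decreases $\sum_j|\on{wt}(g_j)+q|$. After finitely many steps, all $g_j$ are invariant.
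\end{proof}

\subsection{A numerically trivial cycle}

\begin{lemma}\label{lem-curves}
There are smooth rational curves $\gamma_1\subset S_1$, $\gamma_2\subset S_{-1}$ and $\gamma_3,\gamma_4\subset S_0$ such that every line bundle on $Y$ has degree zero on $\gamma_1+\gamma_2+\gamma_3+\gamma_4$. For $L=(a_1,a_2,a_3,a_4;q)$, we have
\[
L\cdot\gamma_1=-\mu_L(c_1),\qquad L\cdot\gamma_2=-\mu_L(c_{-1}),\qquad L\cdot\gamma_3=L\cdot\gamma_4=\mu_L(c_0).
\]
\end{lemma}

\begin{proof}
The quadric surface $Q\cap\{x_3=\cdots=x_m=0\}$ is $\PP^1\times\PP^1$, and $T$ acts on each factor by $\zeta\mapsto t\zeta$. The point $(\infty,\infty)$ has weight $1$, the point $(0,0)$ has weight $-1$, and the other two fixed points have weight $0$. Take this surface in both quadrics, and the point $[1:0:\cdots:0]$ in the other factors. We obtain an invariant subvariety $(\PP^1)^4\subset W$. It contains the fixed points
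\[
o_1=(\infty,\infty,0,0),\quad o_2=(0,0,\infty,\infty),\quad o_3=(0,\infty,0,\infty),\quad o_4=(\infty,0,\infty,0),
\]
of types $c_1,c_{-1},c_0,c_0$.

For $j=1,2$, let the two zero entries of $o_j$ vary in $\PP^1\setminus\{\infty\}$. For $j=3,4$, let the two infinite entries vary in $\PP^1\setminus\{0\}$. This gives an affine plane with origin $o_j$, on which $T$ acts with weight $1$ for $j=1,2$ and with weight $-1$ for $j=3,4$. By (\ref{eq-monotone}), the punctured plane lies in $U$. Let $\gamma_j\simeq\PP^1$ be its image in $Y$.

Every line bundle on $Y$ is the descent of a linearized line bundle $L$ on $W$. Indeed, one can pull back a divisor to $U$ and take its closure. Let $\chi_j$ be the weight of a semi-invariant section which trivializes $L$ on the $j$-th plane. As in Lemma \ref{lem-S}(2), the degree $L\cdot\gamma_j$ is $-\chi_j$ for $j=1,2$ and $\chi_j$ for $j=3,4$. This gives the displayed formulas.

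The restriction of $L$ to $(\PP^1)^4$ is an exterior product of linearized line bundles. In each factor, both pairs $\{o_1,o_2\}$ and $\{o_3,o_4\}$ project onto $\{0,\infty\}$. Therefore $\chi_1+\chi_2=\chi_3+\chi_4$.
\end{proof}

In particular, $Y$ is not projective.

\section{Complete intersections in a projective bundle}\label{sec:X}

Fix $r\geq2$. From now on, we make the following assumption.

\begin{assu}\label{assumption}
$pe\geq 2m+5r-7$.
\end{assu}

\subsection{The sheaf $\sE$}

Consider the line bundles
\begin{align*}
D&:=(1,0,0,0;0),\\
\Delta&:=(4,4,22,22p-12;-1),\\
M&:=(4,4,22,22p-10;1).
\end{align*}
At the special types, we have
\begin{equation}\label{eq-special}
\mu_D(c_\eps)=\eps,\qquad\mu_\Delta(c_\eps)=-1,\qquad\mu_M(c_\eps)=1 .
\end{equation}

\begin{lemma}\label{lem-classes}
Let $\eps=\pm1$.
\begin{enumerate}
\item For $|k|\leq3$, the bundle $\Delta+kD$ is positive, and its invariant sections generate it on $Y\setminus S$. Those of $\Delta+\eps D$ also generate it along $S_\eps$.
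\item For $|l|\leq2$, the bundle $M+lD$ is positive, and its sections embed $Y\setminus(S_1\cup S_{-1})$. Those of $M-2\eps D$ embed $Y\setminus S_{-\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity is clear. In the notation of (\ref{eq-sh}),
\[
\mu_\Delta=4s+11h-(1+\eta),\qquad \mu_M=4s+11h+(1+\eta).
\]
We claim that $\sigma\mu_\Delta\geq3$ and $\sigma\mu_M\geq3$ at every non-special type. There are three cases.
\begin{itemize}
\item If $\eta=-1$, then $h$ is odd and $\sigma$ is its sign. Both numbers are at least $11-8$.
\item If $\eta=0$ and $i\geq1$, then $h\geq2$ and $\sigma=1$. Both numbers are at least $22-8-1$.
\item If $\eta=i=0$, then $s\neq0$ and $\sigma$ is its sign. Both numbers are at least $4-1$.
\end{itemize}
Since $|\mu_D|\leq1$, we get $\sigma\mu_{\Delta+kD}\geq0$ and $\sigma\mu_{M+lD}>0$ at the non-special types. By (\ref{eq-special}),
\[
\mu_{\Delta+\eps D}(c_\eps)=0,\qquad \mu_{M+lD}(c_0)=1,\qquad \mu_{M-2\eps D}(c_\eps)=-1 .
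\]
Now apply Lemma \ref{lem-sections}.
\end{proof}

Define vector bundles of ranks $3r$ and $2r$ on $Y$ by
\[
F_0:=\bigoplus_{l\in\{-2,0,2\}}(M+lD)^{\oplus r},\qquad
F_1:=\bigoplus_{k\in\{-1,1\}}(M-\Delta+kD)^{\oplus r}.
\]
A map $F_1\to F_0$ is a $3r\times2r$ matrix whose $(l,k)$-block consists of sections of $\Delta+(l-k)D$. Let $\Phi$ be the space of such matrices with entries in $H^0(W,\Delta+(l-k)D)^T$. Choose a general $\varphi\in\Phi$ and set
\[
\sE:=\on{coker}\varphi,\qquad X:=\PP(\sE)\subset\PP(F_0).
\]
We write $\pi$ for the projections to $Y$ and $H$ for the tautological line bundle. Then $X$ is the zero scheme of the section of $\pi^*F_1^\vee\otimes H$ induced by $\varphi$.

\begin{lemma}\label{lem-restriction}
\begin{enumerate}
\item For $\eps=\pm1$, the map $\varphi$ has rank $2r$ along $S_\eps$, and $(M-2\eps D)^{\oplus r}\to\sE$ restricts to an isomorphism $\sO(1)^{\oplus r}\simeq\sE|_{S_\eps}$. All sections of $M$ and of $M+2\eps D$ vanish on $S_\eps$.
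\item The map $\varphi$ vanishes on $S_0$, and $\sE|_{\gamma_j}\simeq\sO(1)^{\oplus3r}$ for $j=3,4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem-S}(2) and (\ref{eq-special}), the restriction of $\varphi$ to $S_\eps$ has the form
\[
\sO(-1)^{\oplus r}\oplus\sO(-3)^{\oplus r}\longrightarrow\sO(1)^{\oplus r}\oplus\sO(-1)^{\oplus r}\oplus\sO(-3)^{\oplus r}.
\]
The summands on the right correspond to $l=-2\eps,0,2\eps$. The last two have negative degree, so they have no sections. The projection of $\varphi$ to these two summands is block triangular. Its diagonal blocks have entries in $\Delta+\eps D$, and they restrict to constant matrices. By Lemma \ref{lem-classes}(1), these matrices are general, hence invertible. So this projection is an isomorphism, and (1) follows.

(2) The entries of $\varphi$ are polynomials of weight $1$, so each of their monomials contains a variable of weight $1$. They vanish on $S_0$ by Lemma \ref{lem-S}(1). Hence $\sE|_{\gamma_j}=F_0|_{\gamma_j}$, and we conclude by Lemma \ref{lem-curves} and (\ref{eq-special}).
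\end{proof}

\subsection{Smoothness}

Let $Y^\circ\subset Y$ be the open set where $\varphi$ has rank $2r$. Over $Y^\circ$, the scheme $X$ restricts to a $\PP^{r-1}$-bundle $X^\circ$.

\begin{prop}\label{prop-smooth}
The scheme $X$ is a smooth complete variety of dimension $2m+pe+f+r-2$. The group $\on{Pic}X$ is generated by $H$ and $\pi^*\on{Pic}Y$.
\end{prop}

\begin{proof}
We first show that $X$ is smooth of codimension $2r$ in $\PP(F_0)$. Over $Y\setminus S$, the space $\Phi$ generates $\mathcal Hom(F_1,F_0)$ by Lemma \ref{lem-classes}(1). Hence it generates $\pi^*F_1^\vee\otimes H$ there, and Bertini's theorem applies. The loci $S_{\pm1}$ lie in $Y^\circ$ by Lemma \ref{lem-restriction}(1). It remains to consider the points over $S_0$.

A point of $\PP(F_0)$ is represented by homogeneous coordinates of a point $w\in U$ and a nonzero row vector $z\in\CC^{3r}$. In these terms, $X$ is given by $z\varphi=0$. Put $d:=pe+2$ and let $y_1,\ldots,y_d$ be the variables of weight $1$. Write
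\[
\varphi=\sum_{j=1}^d y_j\varphi_j+(\text{terms of degree at least two in } y_1,\ldots,y_d),
\]
where the $\varphi_j$ do not involve $y_1,\ldots,y_d$. The entries of $\varphi_j$ have weight $0$. Therefore they involve only the variables of weight $0$.

At a point over $S_0$, the differential of $z\varphi$ is $\sum_j(z\varphi_j)\,dy_j$, and the $dy_j$ are independent by Lemma \ref{lem-S}(1). So $X$ is smooth of codimension $2r$ at this point if the $d\times2r$ matrix $J$ with rows $z\varphi_j$ has rank $2r$.

The matrix $J$ does not depend on the coordinates of weight $-1$. We may therefore replace $x_-$ by $1$ and all other coordinates of weight $-1$ by $0$. The new point still lies over $U$ by (\ref{eq-monotone}). Thus it suffices to check the rank of $J$ on the subset $G\subset\PP(F_0)|_{S_0}$ where all coordinates of weight $-1$ other than $x_-$ vanish. The corresponding points $w\in U$ form a set of dimension $(m-1)+(m-2)$. Dividing by $T$ and adding the fibres of $\PP(F_0)$ gives
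\[
\dim G=(2m-4)+(3r-1).
\]

Fix a point of $G$. Every factor of $W$ has a nonzero coordinate of weight $0$ there, and all the bundles $\Delta+(l-k)D$ are positive. So, as $\varphi$ runs through $\Phi$, the entries of the matrices $\varphi_j$ take arbitrary independent values at this point. Since $z\neq0$, the linear map $\varphi\mapsto J$ is surjective. Hence the $\varphi$ with $\on{rk}J<2r$ at this point form a subset of codimension $d-2r+1$. By Assumption \ref{assumption},
\[
d-2r+1\geq 2m+3r-4>\dim G .
\]
So for general $\varphi$ the matrix $J$ has rank $2r$ on all of $G$. This proves that $X$ is smooth of the stated dimension.

Next, we show that $X\setminus X^\circ$ has codimension at least two in $X$. For $\kappa\geq1$, the locus in $Y\setminus S$ where $\varphi$ has rank $2r-\kappa$ is empty or has codimension $\kappa(r+\kappa)$. Its preimage in $X$ has codimension at least $\kappa(r+\kappa)-\kappa\geq r$. The preimage of $S_0$ has codimension $d-2r\geq3r-1$.

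It follows that $X$ is irreducible and that $\on{Pic}X=\on{Pic}X^\circ$. The latter group is generated by $H$ and $\pi^*\on{Pic}Y^\circ$, and every line bundle on $Y^\circ$ extends to $Y$.
\end{proof}

\subsection{Projectivity}

\begin{prop}\label{prop-very-ample}
The line bundle $H$ is very ample on $X$.
\end{prop}

\begin{proof}
Let $Z\subset Y$ have length two. By Lemma \ref{lem-very-ample}, it suffices to show that $H^0(Y,F_0)\to H^0(Z,\sE|_Z)$ is surjective. We use Lemma \ref{lem-classes}(2) and Lemma \ref{lem-restriction}(1) throughout.

Suppose that $Z$ is disjoint from $S_1\cup S_{-1}$. Then the sections of each summand of $F_0$ embed $Z$. So $H^0(Y,F_0)$ surjects onto $H^0(Z,F_0|_Z)$.

Suppose that $Z$ is supported in $S_\eps$, where $\eps=\pm1$. By Nakayama's lemma, $(M-2\eps D)^{\oplus r}\to\sE$ is surjective near $S_\eps$. The sections of $M-2\eps D$ embed $Z$, so we are done again.

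In the remaining case, $Z=\{y,y'\}$ with $y\in S_\eps$ and $y'\notin S_\eps$ for some $\eps=\pm1$. The sections of $(M-2\eps D)^{\oplus r}$ span the fibre of $\sE$ at $y$. It remains to span the fibre at $y'$ by sections which vanish at $y$. All sections of $M$ and of $M+2\eps D$ vanish at $y$.
\begin{itemize}
\item If $y'\in S_{-\eps}$, then the sections of $(M+2\eps D)^{\oplus r}$ already span the fibre of $\sE$ at $y'$.
\item If $y'\notin S_{-\eps}$, then $M$ and $M+2\eps D$ are generated at $y'$, and $M-2\eps D$ has a section which vanishes at $y$ but not at $y'$. These sections span the fibre of $F_0$ at $y'$.\qedhere
\end{itemize}
\end{proof}

We embed $X$ in $\PP^N$ by $|H|$. Every fibre of $\pi$ is a projective space on which $H$ restricts to $\sO(1)$, so it is a linear subspace of $\PP^N$.

\section{Lines and the cone of curves}

\subsection{The covering family}

The lines in the fibres of $X^\circ\to Y^\circ$ are parametrized by a Grassmann bundle over $Y^\circ$. Let $V$ be its closure in the Hilbert scheme of lines on $X$. It is irreducible, its lines cover $X$, and all of them are contracted by $\pi$.

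\begin{prop}\label{prop-unique}
The variety $V$ is the unique covering family of lines on $X$.
\end{prop}

\begin{proof}
Let $x\in X^\circ$ be a point such that all coordinates of $y=\pi(x)$ are nonzero. Such points form a dense open set. We claim that a curve $C$ through $x$ which is not contracted by $\pi$ satisfies $H\cdot C\geq2$.

For some summand $M+lD$ of $F_0$, the map $\pi^*(M+lD)\to H$ is nonzero at $x$. Hence
\[
H\cdot C\geq(M+lD)\cdot\pi_*C .
\]
Write $M+lD=L'+L''$ with
\[
L':=(1,1,1,1;0),\qquad L'':=(3+l,3,21,22p-11;1).
\]
Both bundles are positive. At $y$ we have $\lambda_-\leq(-1,-1,0,0)$ and $\lambda_+=(1,1,p,0)$, so $y\in Y_{L'}\cap Y_{L''}$. By Lemma \ref{lem-sections}, each of $L'$ and $L''$ has a section which vanishes at $y$ but not on all of $\pi(C)$. So both have positive degree on $\pi(C)$. This proves the claim.

Thus every line through $x$ belongs to $V$. A general member of a covering family of lines passes through such a point, so every covering family is contained in $V$. Any component of the Hilbert scheme containing $V$ is covering, so it equals $V$.
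\end{proof}

\begin{prop}\label{prop-relation}
There are lines $\ell_1,\ldots,\ell_4$ on $X$, none of them numerically proportional to $[V]$, such that $4[V]=[\ell_1]+[\ell_2]+[\ell_3]+[\ell_4]$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-restriction}, each $\sE|_{\gamma_j}$ is a direct sum of copies of $\sO(1)$. The projection onto one summand defines a curve $\ell_j\subset X$ which maps isomorphically to $\gamma_j$ and has $H\cdot\ell_j=1$. So $\ell_j$ is a line.

Both sides of the relation have degree $4$ with respect to $H$. By Lemma \ref{lem-curves}, both have degree $0$ with respect to $\pi^*\on{Pic}Y$. The relation now follows from Proposition \ref{prop-smooth}. Finally, $\pi^*M\cdot\ell_j=\pm1$ by Lemma \ref{lem-curves} and (\ref{eq-special}), while $\pi^*M\cdot V=0$.
\end{proof}

\subsection{The canonical class}

We have $\det F_0=3rM$ and $\det F_1=2r(M-\Delta)$. By adjunction,
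\begin{align}
-K_X&=\bigl(3rH-\pi^*(K_Y+\det F_0)\bigr)-\bigl(2rH-\pi^*\det F_1\bigr)\notag\\
&=rH+\pi^*\bigl(-K_Y-r(M+2\Delta)\bigr).\label{eq-KX}
\end{align}
In particular, $-K_X\cdot V=r$. It remains to choose the parameters.

\begin{proof}[Proof of Theorem \ref{thm-fano}]
Take
\[
m=12r,\qquad e=66r-1,\qquad p=33r+1,\qquad f=pe-r .
\]
Assumption \ref{assumption} holds because $e\geq29r-7$. We compute
\[
f+1=66rp-p-r+1=r(66p-34).
\]
By Lemma \ref{lem-KY},
\[
-K_Y=r\,(12,12,66,66p-34;-1)=r(M+2\Delta).
\]
So (\ref{eq-KX}) gives $-K_X=rH$. The variety $X$ is smooth by Proposition \ref{prop-smooth}, and $H$ is very ample by Proposition \ref{prop-very-ample}. This proves (1). Parts (2) and (3) are Propositions \ref{prop-unique} and \ref{prop-relation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-linear}]
Take $m=2$, $p=1$, $f=0$ and $e=n-r-2$. Assumption \ref{assumption} reads $e\geq5r-3$, which is equivalent to $n\geq6r-1$. By Propositions \ref{prop-smooth} and \ref{prop-very-ample}, the variety $X$ is smooth and projective of dimension $n$. The remaining assertions are Propositions \ref{prop-unique} and \ref{prop-relation} and formula (\ref{eq-KX}).
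\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quotient}]
The variety $Y$ is smooth and complete by Proposition \ref{prop-Y}, and it is not projective by Lemma \ref{lem-curves}. The fibres of $\pi$ were described in Section \ref{sec:X}, and $\pi$ contracts the lines of $V$ by the definition of $V$.
\end{proof}

\begin{ex}
Let $r=2$ and $n=11$ in Theorem \ref{thm-linear}. Then $Y$ is a $10$-dimensional quotient of an open subset of $(\PP^1)^4\times\PP^7$, and $X$ is cut out by four equations in a $\PP^5$-bundle over $Y$. Exactly one line passes through a general point of $X$, and its class is not extremal.
\end{ex}

\end{document}
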